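\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}\newcommand{\p}{\mathfrak{p}}\newcommand{\q}{\mathfrak{q}}
\newcommand{\rbar}{\bar r}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Ht}{Ht}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}
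\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\begin{document}
\title[Joint Sato--Tate]{The joint Sato--Tate conjecture for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Satake parameters of any finite number of non-CM, pairwise
twist-inequivalent, regular algebraic cuspidal automorphic representations of
$\GL_2$ over a totally real field are jointly equidistributed. This was known
for at most two representations. The tensor products of symmetric powers which
govern the problem have repeated Hodge--Tate weights. We prove that they are
potentially automorphic, by combining automorphy lifting in regular weight with
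a converse theorem in which all the twists have one fixed, very regular,
infinity type.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{}
Let $F$ be a totally real field, and let $\pi_1,\dots,\pi_k$ be regular
algebraic cuspidal automorphic representations of $\GL_2(\A_F)$, none of CM type
and no two twists of each other. We prove that their Sato--Tate distributions
are independent. When the central characters are trivial, and the normalised
Hecke eigenvalues are written $2\cos\theta_{i,v}$, this says that
$(\theta_{1,v},\dots,\theta_{k,v})$ is equidistributed in $[0,\pi]^k$ for the
measure
\[ \prod_{i=1}^k \frac2\pi\sin^2\theta_i\,d\theta_i . \]
There is no restriction on $k$, on the weights or on the levels. The full
statement, Theorem \ref{thm:main}, allows any central characters, and also a
Chebotarev condition in any compositum of a totally real and an abelian
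extension of $F$.

The case $k=1$ is the theorem of Barnet-Lamb, Gee and Geraghty \cite{BLGG},
which followed \cite{HSBT} and \cite{BLGHT}. Newton and Thorne \cite{NT} have
since shown that the symmetric powers of $\pi_1$ are automorphic over $F$
itself. The case $k=2$ was proved by Harris \cite{Har} for elliptic curves and
by Wong \cite{Won} for Hilbert modular forms with trivial character. Thorner
\cite{Tho} allowed any characters and obtained a rate of convergence. To our
knowledge no case with $k\ge3$ appears in the literature, even for three
elliptic curves over $\Q$.

The difficulty for $k\ge3$ is the following. One has to control the
$L$-functions of all the representations
$\Sym^{a_1}\pi_1\otimes\dots\otimes\Sym^{a_k}\pi_k$. Rankin--Selberg theory
handles two factors. For three, one would like to know that
$\Sym^{a_1}\pi_1\otimes\Sym^{a_2}\pi_2$ is potentially automorphic. This is
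accessible by \cite{BLGGT} when its Hodge--Tate weights are distinct. But they
are never distinct when $a_1$ and $a_2$ are both large, and their multiplicities
are unbounded.

Our approach is to tensor with one $\pi=\pi_i$ at a time. Suppose that $\Pi$ is
cuspidal on $\GL_n$, with no condition at infinity, and put $N=2n$. Let $\tau$
be a generic cuspidal representation of $\SO_{2N+1}$ whose components at
infinity are discrete series far from the walls. Then $\pi\otimes\tau$ has
distinct Hodge--Tate weights. After a base change which does not depend on
$\tau$, and under a few local conditions, lifting theorems show that it is
automorphic. The $L$-function of $(\pi\otimes\Pi)\times\tau$ is then the
Rankin--Selberg $L$-function of $\Pi\times(\pi\otimes\tau)$, so it is entire and
has a functional equation. The main new ingredient is a converse theorem,
Theorem \ref{thm:converse}, which says that these twists suffice to make
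$\pi\otimes\Pi$ automorphic. The converse theorems of Cogdell and
Piatetski-Shapiro \cite{CPS} do not apply here, since they require twists of
every infinity type, most of which have no Galois representations.

Here is the idea of its proof. The Euler product which we wish to show is
automorphic has a Whittaker function on $\GL_N$, and the Fourier series formed
from it defines a family of distributions $\mu_h$ on an adelic affine space,
indexed by $h\in\GL_N(\A)$. The mass of $\mu_h$ at the origin, if it exists, is
an automorphic function of $h$ with the right Hecke eigenvalues. We therefore
have to show that $\mu_h$ has atoms. We realise $\mu_h$ as one term of a
Poincar\'e series on $\SO_{2N+1}$, whose terms are indexed by maximal isotropic
subspaces and whose spectral expansion involves only the given twists. Near a
point which is not close to a rational point of small height, all the relevant
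isotropic subspaces of small height contain a common line. A Hecke relation
along this line, together with the functional equation, then shows that $\mu_h$
is negligible there.

The local theory that we use is that of Soudry \cite{Sou}, applied to vectors of
the kind studied by Tsai \cite{Tsa} and Cheng \cite{Che}. The use of Poincar\'e
series to prove a converse theorem, under different hypotheses, goes back to
Venkatesh \cite{Ven}. On the Galois side we use Taylor's method with two primes
\cite{Tay}, and a Weil restriction device which we know from \cite{Sno}. Chains
of congruences for $\GL_2$ are tensored with a fixed representation in
\cite{AD} and \cite{NT}.

We do not obtain automorphy over $F$ itself, nor a rate of convergence. One
expects independence from the Artin symbol in an arbitrary Galois extension of
$F$, and our method does not give this.

Section \ref{sec:notation} fixes notation. Section \ref{sec:converse} contains
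the converse theorem, and section \ref{sec:galois} supplies its hypothesis. In
section \ref{sec:main} we combine the two and deduce the equidistribution
theorem.

\section{Notation}\label{sec:notation}
Throughout, $F$ is a totally real field with adele ring $\A=\A_F$ and absolute
Galois group $G_F$. Absolute values are normalised so that the product formula
holds. At a finite place we write $\cO_v$, $\varpi_v$, $q_v$ for the integers, a
uniformiser and the order of the residue field. If $T$ is a finite set of places
containing the infinite ones then $\A=F_T\times\A^T$.

We write $\rec$ for the local Langlands correspondence, $\epsilon$ for the
cyclotomic character, and RAESDC for regular algebraic, essentially self-dual
and cuspidal. An RAESDC representation $\pi$ has Galois representations
$r_{l,\iota}(\pi)$. They are compatible with $\rec$ at all places not dividing
$l$, and crystalline at a place above $l$ where $\pi$ is unramified. Moreover
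$\pi$ is essentially tempered. For these facts see \cite[Theorem 2.1.1]{BLGGT}
and \cite{Car}.

For a vector $x$ over $F_v$ let $\|x\|_v$ be the largest absolute value of a
coordinate. For a rational or adelic vector put
$\Ht(x)=\prod_v\max(1,\|x\|_v)$. For an invertible matrix let $\|g\|_v$ be the
largest absolute value of an entry of $g$ or $g^{-1}$, and put
$\|g\|=\prod_v\|g_v\|_v$. We use three standard facts without comment.
\begin{itemize}
\item There are $O(B^{n+1})$ vectors $x\in F^n$ with $\Ht(x)\le B$.
\item A non-zero $x\in F^n$ has $\|x\|_v\ge\Ht(x)^{-1}$ for every $v$.
\item A rational map $f$ over $\Q$ satisfies $\Ht(f(x))\ll\Ht(x)^A$, where the
exponent depends only on $f$.
\end{itemize}

\section{A converse theorem}\label{sec:converse}
In this section $N\ge2$ is an even integer. The letter $A$ denotes a positive
constant which \emph{depends only on $N$}, and which may change from line to
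line. Implied constants may depend on all the data that have been fixed,
including $F$, but never on the level $\m$ introduced below.

\subsection{The twists}\label{subsec:twists}
Let $V$ have basis $e_1,\dots,e_N,e_0,e_{-N},\dots,e_{-1}$ and the symmetric form
with $(e_i,e_j)=1$ if $i+j=0$ and $(e_i,e_j)=0$ otherwise. Let $G=\SO(V)$, and
let $H\cong\SO_{2N}$ be the stabiliser of $e_0$. We identify
$X_0=\langle e_1,\dots,e_N\rangle$ with the column vectors of length $N$, and
write $Q$ for its stabiliser in $G$. For $h\in\GL_N$ let $m(h)\in H$ act by $h$
on $X_0$ and preserve $\langle e_{-N},\dots,e_{-1}\rangle$. For $\xi\in X_0$ let
$u(\xi)$ be the element of the unipotent radical $R_Q$ of $Q$ given by
\[ e_0\mapsto e_0+\xi,\qquad e_{-i}\mapsto e_{-i}-\xi_ie_0-\tfrac12\xi_i\xi
   \quad(1\le i\le N). \]
Let $U\subset G$ and $U_N\subset\GL_N$ be the upper unipotent subgroups. Let
$\psi$ be the standard character of $\A/F$. We use the same letter for the
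character $\psi(u_{1,2}+\dots+u_{N-1,N}+u_{N,0})$ of $U(\A)$, and for its
restriction to $U_N(\A)$. Let $e$ be the row vector $(0,\dots,0,1)$ of
length $N$.

Fix an integer $\kappa\ge2$. We define a generic representation $\tau_v^\circ$
of $G(F_v)$ for each $v$. If $v$ is real, it is the generic discrete series with
infinitesimal character $(N\kappa+\frac12,\dots,2\kappa+\frac12,\kappa+\frac12)$.
If $v$ is finite, choose a tame character of the unramified extension of $F_v$
of degree $2N$ which has order $q_v^N+1$ on the units and sends $\varpi_v$ to
$-1$. Its induction $\phi_v$ to the Weil group of $F_v$ is irreducible and
symplectic, and its image has order dividing $4N(q_v^N+1)$. We let
$\tau_v^\circ$ be the generic supercuspidal representation with parameter
$\phi_v$ \cite{JiS1}.

Let $S\subset T$ be finite sets of places, where $S$ contains the infinite
places, those above $2$ and those ramified over $\Q$. Let $\cA(S,T,\kappa)$ be
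the set of irreducible, globally $\psi$-generic, cuspidal representations $\tau$
of $G(\A)$ with $\tau_v\cong\tau_v^\circ$ for $v\in S$ and $\tau_v$ unramified
for $v\in T\smallsetminus S$. There is no condition outside $T$.

By \cite{CKPSS} and \cite{JiS2}, such a $\tau$ has a self-dual lift
$\tau^\sharp$ to $\GL_{2N}(\A)$ which is the local functorial lift at every
place. The local lift preserves Shahidi's twisted $\gamma$-factors, and $\tau_v$
is tempered if $\tau_v^\sharp$ is. As $\phi_v$ is irreducible, $\tau^\sharp$ is
cuspidal. It is thus RAESDC, and $\tau$ is tempered everywhere.

For $v\notin S$ and $\alpha=(\alpha_1,\dots,\alpha_N)\in\C^N$ put
\[ L(s,\alpha\times\tau_v)=\prod_{\alpha_i\ne0}L(s,\tau_v^\sharp\otimes\chi_{\alpha_i}), \]
where $\chi_a$ is the unramified character sending $\varpi_v$ to $a$. Define
$\varepsilon(s,\alpha\times\tau_v)$ in the same way.

\begin{thm}\label{thm:converse}
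There is a constant $\kappa_0(N)$, independent of $F$, such that the following
holds for $\kappa\ge\kappa_0(N)$. For each $v\notin S$ let
$\alpha_v,\alpha_v^*\in\C^N$ have entries of absolute value at most $q_v^{1/2}$.
For $v\notin T$ assume that the entries of $\alpha_v$ have absolute value $1$
and that $\alpha_v^*=\alpha_v^{-1}$. Let $\Gamma(s)$ be holomorphic on
$\Re s<0$, with polynomial growth on vertical lines. Suppose that for every
$\tau\in\cA(S,T,\kappa)$:
\begin{enumerate}
\item $L^S(s,\alpha\times\tau)=\prod_{v\notin S}L(s,\alpha_v\times\tau_v)$
extends to an entire function, with at most exponential growth in vertical
strips;
\item for $\Re s<0$ we have
\[ L^S(s,\alpha\times\tau)=\Gamma(s)\prod_{v\notin T}\varepsilon(s,\alpha_v\times\tau_v)
   \cdot L^S(1-s,\alpha^*\times\tau). \]
\end{enumerate}
Then there is an isobaric automorphic representation of $\GL_N(\A)$ with Satake
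parameter $\alpha_v$ at every $v\notin T$.
\end{thm}

The proof occupies the rest of this section. It uses a large number $\sigma$ and
a larger number $b$. We shall choose $\sigma$ in terms of $N$, then $b$ in terms
of $N$ and $\sigma$, and finally $\kappa_0$ in terms of $N$ and $b$.

\subsection{Local test functions}
Let $v\in S$. Choose a $K_v$-finite unit vector $x_v$ of $\tau_v^\circ$, where
$K_v$ is the standard maximal compact subgroup. Let $f_v(g)$ be
$\overline{\langle gx_v,x_v\rangle}$ times the formal degree. This has compact
support if $v$ is finite. If $v$ is real, it decays faster than any prescribed
power of $\|g\|_v$ once $\kappa$ is large in terms of that power and $N$
\cite{TV}. In particular $f_S=\prod_{v\in S}f_v$ is integrable. It acts on a
unitary representation as the orthogonal projection onto
$x_S\otimes\Hom(\tau_S^\circ,\cdot)$.

The Whittaker functions of $\tau_v^\circ$ are square integrable modulo $U(F_v)$;
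for real $v$ see \cite[\S\S15.2--15.3]{Wal}. So there is
$\Phi_v^0\in C_c^\infty(U(F_v)\backslash G(F_v),\psi)$ with
$\Phi_v:=R(f_v)\Phi_v^0\ne0$. Let $u\in U(F_v)$, let $a$ be diagonal and let
$k\in K_v$. If $um(a)kx$ lies in the support of $\Phi_v^0$ then
$\|x\|_v\gg\|a\|_v$. Hence, for $\kappa$ large in terms of $N$ and $b$,
\begin{equation}\label{eq:decay}
\Phi_v(um(a)k)\ll\|a\|_v^{-b}.
\end{equation}

Now let $v\notin S$. Define $W_{\alpha_v}$ on $\GL_N(F_v)$ by
\[ W_{\alpha_v}(u\varpi_v^\lambda k)=\psi(u)\,\delta^{1/2}(\varpi_v^\lambda)\,s_\lambda(\alpha_v)
   \qquad(u\in U_N(F_v),\ k\in\GL_N(\cO_v)), \]
where $\delta$ is the modulus character of the Borel subgroup and $s_\lambda$ is
the Schur function. The value is taken to be $0$ unless
$\lambda_1\ge\dots\ge\lambda_N$. For $v\in T$ it is also taken to be $0$ unless
$\lambda_N\ge0$. For $v\notin T$ this is the spherical Whittaker function of the
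irreducible tempered principal series with parameter $\alpha_v$. In all cases
\begin{equation}\label{eq:Wbound}
|W_{\alpha_v}(\varpi_v^\lambda)|\le q_v^{A\sum_i|\lambda_i|}.
\end{equation}
Let $\tau\in\cA(S,T,\kappa)$, and let $W$ be a right $H(\cO_v)$-invariant
function in the $\psi^{-1}$-Whittaker model of $\tau_v$. Put
\[ Z(W,\alpha_v,s)=L(2s,\wedge^2\alpha_v)\int_{U_N(F_v)\backslash\GL_N(F_v)}
   W(m(h))W_{\alpha_v}(h)|\det h|^{s-N/2}\,dh, \]
where $L(2s,\wedge^2\alpha)=\prod_{i<j}(1-\alpha_i\alpha_jq_v^{-2s})^{-1}$.

\begin{lem}\label{lem:local}
Let $P(W,\alpha_v,s)=Z(W,\alpha_v,s)/L(s,\alpha_v\times\tau_v)$.
\begin{enumerate}
\item If $W$ is spherical then $P(W,\alpha_v,s)=W(1)$.
\item If $v\notin T$ then $P(W,\alpha_v,s)\in\C[q_v^{\pm s}]$ and
\[ P(W,\alpha_v^{-1},1-s)=\varepsilon(s,\alpha_v\times\tau_v)P(W,\alpha_v,s). \]
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the Casselman--Shalika formula and Littlewood's identity
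\[ \sum_\lambda s_\lambda(x_1,\dots,x_N)\,sp_\lambda(y_1,\dots,y_N)
 =\frac{\prod_{i<j}(1-x_ix_j)}{\prod_{i,j}(1-x_iy_j)(1-x_iy_j^{-1})}, \]
in which the $x_i$ are allowed to vanish.

For (2), the Iwasawa decomposition of $H$ shows that our integral is the
$\SO_{2N+1}\times\GL_N$ Rankin--Selberg integral of $W$ against the spherical
section induced from $W_{\alpha_v}|\det|^{s-1/2}$ on $Q\cap H$. As $N$ is even,
the intertwining operator sends this section to a multiple of the spherical
section for $(\alpha_v^{-1},1-s)$. These integrals are rational in $q_v^{-s}$
and satisfy a local functional equation \cite{Sou} whose $\gamma$-factor is
Shahidi's \cite{Kap}. Since $G$ has trivial centre, this gives the stated
identity up to a factor independent of $\tau_v$ and $W$. Comparing with (1) for
an unramified representation shows that the factor is $1$.

By temperedness, the integrand at $\varpi_v^\lambda$, including the measure, is
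bounded by $q_v^{-\Re s\sum\lambda_i}$ times a polynomial in $\lambda$. It is
supported on dominant $\lambda$ with $\lambda_N$ bounded below. So $P$ is
holomorphic for $\Re s>0$. By the functional equation it is also holomorphic for
$\Re s<1$.
\end{proof}

\subsection{Poincar\'e series}
Let $\m$ be an integral ideal prime to $T$, and write $M$ for its norm. For
$v\notin S$ put
\[ J_v=\{k\in G(\cO_v): ke_0\equiv e_0 \bmod\m\}\supset H(\cO_v). \]
Let $\Phi_{v,s}$ be the function supported on $Q(F_v)J_v$ with
\[ \Phi_{v,s}(u\,m(h)\,j)=\psi(u)\,W_{\alpha_v}(h)\,|\det h|^{s+N/2}\,
   \mathbf 1(eh\in\m^{-1}\cO_v^N) \]
for $u\in R_Q(F_v)$ and $j\in J_v$. The last factor makes this well defined,
because $\psi(m(h)u(\xi)m(h)^{-1})=\psi(eh\xi)$. The function transforms by
$\psi$ under $U(F_v)$. Put $\Phi_s=\prod_{v\in S}\Phi_v\prod_{v\notin S}\Phi_{v,s}$.

If $X\subset V$ is a maximal isotropic $F$-subspace, choose $\gamma\in G(F)$
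with $\gamma X=X_0$, and set
\[ E_X(g,s)=\sum_{\delta\in U_N(F)\backslash\GL_N(F)}\Phi_s(m(\delta)\gamma g),
   \qquad E(g,s)=L^S(2s,\wedge^2\alpha)\sum_XE_X(g,s). \]
Thus $\sum_XE_X$ is the sum of $\Phi_s$ over $U(F)\backslash G(F)$. Define
$E_X^*$ and $E^*$ in the same way with $\alpha^*$ in place of $\alpha$, keeping
$\m$ and the $\Phi_v$ for $v\in S$.

Let $\omega_X\in\wedge^NV$ span $\wedge^NX$. Put
\[ H_g(X)=\prod_v\|g_v^{-1}\omega_X\|_v,\qquad H(X)=H_1(X). \]
Then $H_g(X)\gg\|g\|^{-N}H(X)$, and there are $O(B^A)$ subspaces with
$H(X)\le B$. The Weyl translates of the big cell cover $Q\backslash G$ and each
has an algebraic section. So we can take $\|\gamma\|\ll H(X)^A$. In particular
$X$ has a basis of height $O(H(X)^A)$.

\begin{lem}\label{lem:geometric}
The following statements hold for $E_X$ and for $E_X^*$.
\begin{enumerate}
\item If $b$ is large in terms of $N$ and $\sigma$, then for
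$1\le\Re s\le2\sigma$ the series converges absolutely, locally uniformly in $g$,
and
\[ E_X(g,s)\ll(M\|g\|H(X))^A\,H_g(X)^{-\Re s}. \]
The same bound holds for the sum of the absolute values of the terms.
\item All its terms vanish unless
$|(y,g_ve_0)|_v\le|\m|_v\|g_v^{-1}y\|_v$ for all $y\in X$ and $v\notin S$.
\end{enumerate}
\end{lem}
\begin{proof}
All terms vanish unless $\gamma g_v=qj$ with $q\in Q(F_v)$ and $j\in J_v$, for
every $v\notin S$. In that case $x=jg_v^{-1}y$ lies in $X_0\otimes F_v$, and
$(y,g_ve_0)=(x,je_0)=(x,je_0-e_0)$. This proves (2).

For (1), write $\gamma g=u\,m(h)k$ with $u\in R_Q(\A)$ and $k_v\in K_v$. We may
assume that $k_v\in J_v$ for $v\notin S$. Then $\|h\|\ll\|\gamma g\|$ and
$|\det h|\asymp H_g(X)^{-1}$. Given $\delta$, let $a_v$ be the diagonal part in
the Iwasawa decomposition of $\delta h_v$, and put
\[ Y=\prod_{v\in S}\|a_v\|_v,\qquad \Delta=\prod_{v\notin S}|\det a_v|_v. \]
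By the product formula $Y^{-N}\le\Delta/|\det h|\le Y^N$. If the term indexed by
$\delta$ is non-zero, the entries of $a_v$ lie in $\m^{-1}\cO_v$ for
$v\notin S$. By \eqref{eq:decay} and \eqref{eq:Wbound} the term is
\[ \ll Y^{-b}(M^{2N}/\Delta)^A\Delta^{\Re s+N/2}
   \ll(M\|h\|)^A\,|\det h|^{\Re s}\,Y^{A+2N\sigma-b}. \]
The coset $U_N(F)\delta$ is determined by the exterior products $w_r$ of the
last $r$ rows of $\delta$, for $1\le r\le N$. The norm of $w_rh_v$ is, up to a
bounded factor at the real places, the absolute value of the product of the last
$r$ entries of $a_v$. So $\Ht(w_r)\ll(M\|h\|Y)^r$. There are therefore
$O((M\|h\|B)^A)$ non-zero terms with $Y\le B$, and we conclude by summing over
dyadic ranges of $Y$.
\end{proof}

In particular $E$ and $E^*$ converge absolutely for $A\le\Re s\le2\sigma$. We
take $\sigma$ to lie in this range.

\begin{lem}\label{lem:spectral}
For each $g$, the function $E(g,s)$ extends to an entire function of $s$ with at
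most exponential growth in vertical strips. On the line $\Re s=1-2\sigma$ it
satisfies $E(g,s)=\Gamma(s)E^*(g,1-s)$.
\end{lem}
\begin{proof}
Put $J=\prod_{v\notin S}J_v$, and let $\mathcal V$ be the image of $R(f_S)$ on
$L^2(G(F)\backslash G(\A))^J$. As $S$ contains a finite place, $\mathcal V$
consists of cusp forms. They have fixed level, $K_\infty$-types and
infinitesimal character, so $\mathcal V$ is finite dimensional. Choose an
orthonormal basis of pure tensors $\varphi$ in irreducible cuspidal
representations $\tau$.

Write $\prod_{v\notin S}\Phi_{v,s}$ as the sum of its restrictions $\Phi'$ to
the double cosets for $U(\A^S)$ and $J$. The Poincar\'e series of
$\Phi_S^0\Phi'$ has compact support. That of $\Phi_S\Phi'$ is its image under
$R(f_S)$, so lies in $\mathcal V$, and its inner product with $\varphi$ is
$\int_{U(\A)\backslash G(\A)}\Phi_S^0\Phi'\,\overline{W_\varphi}$. Here
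$W_\varphi$ is the Whittaker coefficient, which vanishes unless
$\tau\in\cA(S,T,\kappa)$. In that case
$\overline{W_\varphi}=\prod_vW_v$, with $W_v$ in the $\psi^{-1}$-model of
$\overline{\tau}_v\cong\tau_v$, and $W_v(1)=1$ for $v\notin S$ prime to $\m$.

The sum over $\Phi'$ converges absolutely for $\Re s\ge A$. The modulus
character of $Q$ is $|\det h|^N$, so Lemma \ref{lem:local}(1) gives
\[ E(g,s)=\sum_\varphi c_\varphi\,\varphi(g)\,L^S(s,\alpha\times\tau)
   \prod_{v\mid\m}P(W_v,\alpha_v,s). \]
The constant $c_\varphi$ is the integral of $\Phi_S^0W_S$ times a volume
depending on $\m$. The same formula holds for $E^*$, with $\alpha^*$ and the
same $c_\varphi$. Now apply Lemma \ref{lem:local}(2) and the hypotheses of the
theorem to each term.
\end{proof}

\subsection{A family of distributions}
Write $\Oh=\prod_{v\notin T}\cO_v$. By a lattice we mean a compact open
$\Oh$-submodule of $(\A^T)^N$, and we give $\Oh^N$ volume $1$. Fix
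$g_0\in G(F_T)$, and for $y\in\GL_N(\A)$ put
\[ \Psi(y)=\Phi_{T,\sigma}(m(y_T)g_0)\,|\det y_T|^{-\sigma-N/2}
   \prod_{v\notin T}W_{\alpha_v}(y_v). \]
Here $\Phi_{T,\sigma}$ is the part of $\Phi_\sigma$ at $T$, which does not
depend on $\m$. For $h\in\GL_N(\A)$ and $\beta\in C_c^\infty((\A^T)^N)$ put
\[ \mu_h(\beta)=\sum_{\delta\in U_N(F)\backslash\GL_N(F)}\Psi(\delta h)\,\widehat\beta(e\delta),
   \qquad\widehat\beta(w)=\int\beta(\xi)\psi(w\xi)\,d\xi. \]
We apply $\mu_h$ to compact open sets through their characteristic functions.
If $\xi\in(\A^T)^N$ and $\Lambda=\m h^T\Oh^N$, the definitions give
\begin{equation}\label{eq:muE}
\mu_h(\xi+\Lambda)=\vol(\Lambda)\,|\det h|^{-\sigma-N/2}\,
E_{X_0}(u(\xi)m(h)g_0,\sigma).
\end{equation}
As $\m$ is arbitrary, the series for $\mu_h(\beta)$ converges absolutely and
locally uniformly in $h$. As a function of $h$ it is, for every $v\notin T$,
right $\GL_N(\cO_v)$-invariant and a Hecke eigenfunction with parameter
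$\alpha_v$.

Fix a prime $\q\notin T$, with uniformiser $\varpi$ and norm $q$.

\begin{defn}
We say that $\xi\in(\A^T)^N$ is \emph{$\m$-close} to $\xi_0\in F^N$ if
\[ \Ht(\xi_0)\le M^{1/100}\quad\text{and}\quad
   \prod_{v\mid\m}\max\bigl(1,\|\xi_v-\xi_0\|_v/|\m|_v\bigr)\le M^{1/100}. \]
\end{defn}

\begin{prop}\label{prop:minor}
There is $\eta=\eta(N)>0$ such that the following holds if $\sigma$ is large in
terms of $N$. Let $M$ be sufficiently large, let $\|h\|\le M^\eta$ and
$\Ht(\xi)\le M^\eta$, and suppose that $\xi$ is not $\m$-close to any element of
$F^N$. Then
\[ \mu_h(\xi+\m\Oh^N)\ll M^{-N-1}. \]
\end{prop}
\begin{proof}
We choose small positive numbers $\rho$, $\eta_1$, $\eta$ in this order. They
depend only on $N$. Put $B=M^\rho$, and let $D=q^i$ be the least power of $q$
which is at least $M^{\eta_1}$.

\medskip{\sl Step 1: A common line.} Let $\mathcal X$ be the set of $X$ with
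$H(X)\le B$ such that every non-zero $y\in X$ satisfies
\begin{equation}\label{eq:near}
\prod_{v\mid\m}\max\Bigl(1,\frac{|(y,e_0+\xi_v)|_v}{|\m|_v\|y\|_v}\Bigr)\le B.
\end{equation}
We claim that some non-zero $z\in X_0$ is orthogonal to every $X\in\mathcal X$.
If not, there are $y_1,\dots,y_N$ of height $O(B^A)$, each in a member of
$\mathcal X$, for which the linear forms $(y_j,\cdot)$ on $X_0$ are independent.
Let $\xi_0\in F^N$ solve the equations $(y_j,e_0+\xi_0)=0$. Then
$\Ht(\xi_0)\ll B^A$, and $(y_j,\xi_v-\xi_0)=(y_j,e_0+\xi_v)$. Cramer's rule and
\eqref{eq:near} give
\[ \prod_{v\mid\m}\max(1,\|\xi_v-\xi_0\|_v/|\m|_v)\ll B^A. \]
For small $\rho$ this makes $\xi$ $\m$-close to $\xi_0$, a contradiction. The
vector $z$ is isotropic, so by maximality it lies in every $X\in\mathcal X$.

\medskip{\sl Step 2: A Hecke relation.} For a row vector $x\in\cO_\q^{N-1}$ put
$n(x)=\left(\begin{smallmatrix}1&x\\0&1_{N-1}\end{smallmatrix}\right)$. Let
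\[ \mathcal U=\sum_{x\bmod\varpi}n(x)\diag(\varpi,1,\dots,1). \]
This operator preserves the $N$-dimensional space of vectors fixed by the
parahoric subgroup of type $(1,N-1)$ in the principal series with parameter
$\alpha_\q$. Its eigenvalues there, read off from the Jacquet module, are
$q^{(N-1)/2}$ times the entries of $\alpha_\q$. Put $j_0=(N+1)i$. Expressing
$\mathcal U^{-j_0}$ as a polynomial in $\mathcal U$ of degree less than $N$, we
find that
\[ W_{\alpha_\q}=\sum_{j=j_0}^{j_0+N-1}c_j\,\mathcal U^jW_{\alpha_\q},\qquad c_j\ll D^A. \]
Choose $k\in\GL_N(\cO_\q)$ with $h_\q ke_1\in F_\q z$. The function
$W_{\alpha_\q}$ is invariant under $k$ and has unitary central character. Hence
\begin{equation}\label{eq:hecke}
\mu_h=\sum_tc_t\,\mu_{ht},\qquad\sum_t|c_t|\ll D^A,
\end{equation}
where $t$ runs over the elements
\[ t=k\,n(x)\,t_0,\qquad t_0=\diag(\varpi^{j-i},\varpi^{-i},\dots,\varpi^{-i}) \]
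of $\GL_N(F_\q)$, with $j_0\le j<j_0+N$ and $x$ taken modulo $\varpi^j$.

Fix such a $t$. There is a multiple $\m'$ of $\m$, prime to $T$ and of norm
$O(MD^A)$, for which $\Lambda'=\m'h^Tt\,\Oh^N$ is contained in $\m\Oh^N$ with
index $O(D^A)$. Let $\xi'+\Lambda'$ be one of the cosets in $\xi+\m\Oh^N$. In
the rest of the proof the Poincar\'e series have level $\m'$, and are evaluated
at
\[ g=u(\xi')m(ht)g_0=g_1m(t_0)g_0,\qquad g_1=u(\xi')m(hkn(x))\in Q(\A). \]
We have $\|g\|\ll D^A$ and $\|g_1\|\ll M^{3\eta}$. Choose $\eta_1$ so that
$D^2\|g\|^N\le B^{1/2}$ for large $M$, and then $\eta$ so that
$M^{3N\eta}\le D^{1/10}$.

\medskip{\sl Step 3: Heights.} Since $|\det t|\asymp D^{-1}$, we have
\begin{equation}\label{eq:ht0}
D^{0.9}\ll H_g(X_0)\asymp|\det ht|^{-1}\ll D^{1.1}.
\end{equation}
If $H(X)>B$ then
\begin{equation}\label{eq:ht1}
H_g(X)\gg\|g\|^{-N}H(X)\ge D^2H(X)^{1/2}.
\end{equation}
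Suppose now that $X\ne X_0$, that $H(X)\le B$, and that $E_X(g,\cdot)$ or
$E_X^*(g,\cdot)$ is non-zero. For $v\mid\m$ we have $g_ve_0=e_0+\xi_v'$ and
$\xi_v'\equiv\xi_v\bmod\m$. So Lemma \ref{lem:geometric}(2) bounds the left side
of \eqref{eq:near} by $\|g\|\le B$. Thus $X\in\mathcal X$ and $z\in X$.

It follows that $g_{1,\q}^{-1}X$ contains $e_1$ and is orthogonal to $e_1$.
Hence $g_{1,\q}^{-1}\omega_X$ involves only those basis vectors
$e_I=\bigwedge_{r\in I}e_r$ with $1\in I$ and $-1\notin I$. If in addition
$I\ne\{1,\dots,N\}$, then $m(t_0)^{-1}$ multiplies $e_I$ by a scalar of absolute
value at least
\[ q^{j-i}q^{-(N-2)i}\ge D^2. \]
The group $Q$ acts on $\wedge^NV/\wedge^NX_0$, and the image
$\overline\omega_X$ of $\omega_X$ in this quotient is non-zero. The product
formula now gives
\begin{equation}\label{eq:ht2}
H_g(X)\gg D^2\prod_v\|g_{1,v}^{-1}\overline\omega_X\|_v\gg D^2\|g_1\|^{-N}\gg D^{1.9}.
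\end{equation}

\medskip{\sl Step 4: The functional equation.} Insert \eqref{eq:ht0},
\eqref{eq:ht1} and \eqref{eq:ht2} into Lemma \ref{lem:geometric}(1). For
$\sigma$ large and $\Re s\in\{\sigma,2\sigma\}$ we obtain
\begin{equation}\label{eq:split}
E_{X_0}(g,s)\ll M^AD^{-0.9\Re s},\qquad
\sum_{X\ne X_0}|E_X(g,s)|\ll M^AD^{-1.9\Re s},
\end{equation}
and likewise for the $E_X^*$. So $E(g,s)$ and $E^*(g,s)$ are
$O(M^AD^{-1.8\sigma})$ on $\Re s=2\sigma$. By Lemma \ref{lem:spectral}, the
entire function $e^{(s-\sigma)^2}E(g,s)$ satisfies this bound on both edges of
the strip $1-2\sigma\le\Re s\le2\sigma$; here we use that $\Gamma$ does not
depend on $\m'$. The function tends to zero at infinity in the strip, so the
maximum principle gives $E(g,\sigma)\ll M^AD^{-1.8\sigma}$.

The second bound in \eqref{eq:split} now improves the first to
$E_{X_0}(g,\sigma)\ll M^AD^{-1.8\sigma}$. By \eqref{eq:muE} and \eqref{eq:ht0},
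\[ \mu_{ht}(\xi'+\Lambda')\ll M^AD^{-0.7\sigma}. \]
Summing over $\xi'$, and over $t$ in \eqref{eq:hecke}, gives
$\mu_h(\xi+\m\Oh^N)\ll M^{A-0.7\eta_1\sigma}$. As $A$ and $\eta_1$ depend only
on $N$, we can choose $\sigma$ to make the exponent at most $-N-1$.
\end{proof}

\subsection{Atoms}
We now fix $\sigma$, and with it $b$ and $\kappa_0$.

\begin{lem}\label{lem:annulus}
Fix $\xi_0\in F^N$ and lattices $\Omega'\subset\Omega$. Let $n$ be large and let
$\|h\|\le q^{\eta n}$. If $\cC\subset\xi_0+\q^n\Omega$ is a coset of
$\q^n\Omega'$ which does not contain $\xi_0$, then $\mu_h(\cC)\ll q^{-(N+3)n}$.
\end{lem}
\begin{proof}
There is a prime $\p$, among the finitely many where $\Omega'$ and $\Omega$
differ, such that $\xi_\p-\xi_0\notin\q^n\Omega'_\p$ for all $\xi\in\cC$. Fix
$\m_0$ with $\m_0\Oh^N\subset\Omega'$. Put $\m=\m_0\q^{2n}\p^r$, where
$q_\p^r\asymp q^n$. Then $M\asymp q^{3n}$, and $\cC$ is a union of $O(q^{2Nn})$
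cosets of $\m\Oh^N$.

Suppose that $\xi\in\cC$ is $\m$-close to $\xi_1$. Then
$\|\xi_1-\xi_0\|_\q\ll q^{-n}$, while $\Ht(\xi_1-\xi_0)\ll q^{3n/100}$. So
$\xi_1=\xi_0$. Closeness at $\p$ then gives
$\|\xi_\p-\xi_0\|_\p\ll q^{-97n/100}|\q^n|_\p$, contrary to the choice of $\p$.
Thus Proposition \ref{prop:minor} applies to each of the cosets, and
$\mu_h(\cC)\ll q^{2Nn}q^{-3(N+1)n}$.
\end{proof}

Taking $\Omega'=\q\Omega$, we see that the limit
\[ c_h(\xi_0)=\lim_{n\to\infty}\mu_h(\xi_0+\q^n\Omega) \]
exists, and that for large $n$ and $\|h\|\le q^{\eta n}$ we have
\begin{equation}\label{eq:atom}
\mu_h(\xi_0+\q^n\Omega)=c_h(\xi_0)+O(q^{-(N+3)n}).
\end{equation}
The lemma for general $\Omega'$ shows that $c_h(\xi_0)$ is independent of
$\Omega$.

\begin{lem}\label{lem:nonzero}
There are $g_0$ and $h$ for which $c_h(0)\ne0$.
\end{lem}
\begin{proof}
First choose $g_0$ with $\Psi(1)\ne0$. We claim that some $\mu_h$ is non-zero.
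Let $\widehat\beta$ be the characteristic function of $e+\q^n\Oh^N$. As
$n\to\infty$, the value $\mu_h(\beta)$ tends to $\sum\Psi(\delta h)$, where the
sum is over the cosets with $e\delta=e$. The $\psi$-Whittaker coefficient of this
function of $h$ is $\Psi$ itself, as one sees by integrating over the columns of
$U_N(F)\backslash U_N(\A)$ in turn, starting with the last. This proves the
claim.

So there are $h$, a lattice $\Omega'=\m_0\Oh^N$, and a coset $\cC_0$ of
$\Omega'$ with $\mu_h(\cC_0)\ne0$. By the pigeonhole principle there are nested
cosets $\cC_n$ of $\q^n\Omega'$ with
\begin{equation}\label{eq:large}
|\mu_h(\cC_n)|\ge q^{-Nn}|\mu_h(\cC_0)|.
\end{equation}
Let $\xi$ lie in all of them. By Proposition \ref{prop:minor}, for large $n$ the
point $\xi$ is $\m_0\q^n$-close to some $\xi^{(n)}\in F^N$. The difference
$\xi^{(n+1)}-\xi^{(n)}$ has height $O(q^{n/50})$ and $\q$-adic norm
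$O(q^{-99n/100})$. So $\xi^{(n)}$ is eventually a constant $\xi_0$, and
$\xi_\q=\xi_0$.

Let $\Omega$ be the lattice generated by $\Omega'$ and $\xi-\xi_0$. Then
$\cC_n\subset\xi_0+\q^n\Omega$ for all $n$. By \eqref{eq:large} and Lemma
\ref{lem:annulus}, we have $\xi_0\in\cC_n$ for large $n$. Comparing
\eqref{eq:large} with \eqref{eq:atom} shows that $c_h(\xi_0)\ne0$.

Finally, replace $g_0$ by $u(-h_T^{-1}\xi_0)g_0$. As $\psi$ is trivial on $F$,
this multiplies $\Psi(\delta h)$ by $\prod_{v\notin T}\psi_v(e\delta\xi_0)$. It
therefore translates $\mu_h$, for this $h$, so as to move $\xi_0$ to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Take $g_0$ as in Lemma \ref{lem:nonzero}, and put
\[ \phi(h)=|\det h_T|\,c_h(0). \]
For $\delta\in\GL_N(F)$, a change of variables gives
$\mu_{\delta h}(\delta\cC)=|\det\delta_T|^{-1}\mu_h(\cC)$. Since $c_h(0)$ is
independent of $\Omega$, it follows that $\phi(\delta h)=\phi(h)$. By
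\eqref{eq:atom}, $\phi$ is continuous, and it is a spherical Hecke eigenfunction
with parameter $\alpha_v$ at each $v\notin T$. Now take
$q^{\eta n}\asymp\|h\|$ in \eqref{eq:atom}. Subdividing into cosets and using
\eqref{eq:muE} and Lemma \ref{lem:geometric}(1) gives
$\mu_h(\q^n\Oh^N)\ll(q^n\|h\|)^A$. So $\phi$ has moderate growth.

It remains to extract an automorphic representation from the non-zero function
$\phi$. After a convolution on $\GL_N(F_T)$ we may assume that it is smooth and
of uniform moderate growth. Take a standard parabolic subgroup, minimal among
those along which $\phi$ has a non-zero constant term, and let
$\mathbf M=\prod_{i=1}^r\GL_{n_i}$ be its Levi subgroup. After translating at
$T$, the normalised constant term is a non-zero cuspidal function $f$ on
$\mathbf M(\A)=\mathbf M(\A)^1\times\R_{>0}^r$. So there is a cusp form
$\varphi$, spherical outside $T$, in an irreducible cuspidal representation
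$\Pi_1\otimes\dots\otimes\Pi_r$ trivial on $\R_{>0}^r$, for which
\[ f_\varphi(a)=\int_{\mathbf M(F)\backslash\mathbf M(\A)^1}f(xa)\overline{\varphi(x)}\,dx \]
is a non-zero continuous function on $\R_{>0}^r$.

For $v\notin T$, a double coset in the spherical Hecke algebra of
$\mathbf M(F_v)$ acts on $f_\varphi$ as its eigenvalue on $\bigotimes_i\Pi_{i,v}$
times a translation. This algebra is finite over the spherical Hecke algebra of
$\GL_N(F_v)$, which acts on $f_\varphi$ through $\alpha_v$. Use two places of
different residue characteristics. It follows that the translates of $f_\varphi$
by a dense subgroup of $\R_{>0}^r$ span a finite dimensional space. By
continuity this space is stable under all translations, so it contains a
quasi-character $\prod_i|\det|^{z_i}$. The quasi-character satisfies the same
Hecke equations as $f_\varphi$. These say that $\boxplus_i\Pi_i|\det|^{z_i}$ has
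Satake parameter $\alpha_v$ for every $v\notin T$.
\end{proof}

\section{Potential automorphy in regular weight}\label{sec:galois}
\subsection{}
We shall use the following lifting theorem. It is Theorem 4.2.1 of \cite{BLGGT},
transferred from CM fields to totally real fields by a quadratic base change and
Lemma 2.2.2 of that paper.

\begin{thm}[Barnet-Lamb, Gee, Geraghty, Taylor]\label{thm:lifting}
Let $l\ge2(n+1)$. Let $r,r':G_F\to\GL_n(\overline\Q_l)$ be regular algebraic,
totally odd, polarized representations, potentially diagonalizable at all places
above $l$. Suppose that their reductions, with their multipliers, are
isomorphic, and are irreducible on $G_{F(\zeta_l)}$. If $r'$ is automorphic of
level prime to $l$, then $r$ is automorphic.
\end{thm}

We recall from \cite[\S1.4]{BLGGT} that a crystalline representation is
potentially diagonalizable if it is ordinary, or if the local field is
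unramified over $\Q_l$ and the Hodge--Tate weights at each embedding lie in an
interval of length $l-2$. The property is preserved by restriction and by tensor
products.

Let $\pi_1,\dots,\pi_k$ be non-CM regular algebraic cuspidal automorphic
representations of $\GL_2(\A_F)$. The point of the next proposition is that the
field $F'$ does not depend on $\tau$.

\begin{prop}\label{prop:galois}
Let $F_*/F$ be a finite totally real Galois extension and let $N_0\ge2$. Let
$\kappa\ge2$ exceed the difference of the two Hodge--Tate weights of each
$\pi_i$ at each embedding. Then there are a finite totally real Galois extension
$F'/F$ containing $F_*$, and odd primes $l\ne l'$ unramified in $F'$ and prime
to the levels of the $\pi_i$, with the following properties. Let
$F\subset F_1\subset F'$ with $F'/F_1$ solvable.
\begin{enumerate}
\item Each $\pi_i$ has a base change to $F_1$, which is regular algebraic,
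cuspidal and non-CM. We write $\pi_{i,F_1}$ for its unitary normalisation.
\item There is a finite place $v_0\nmid ll'$ of $F_1$ for which the following
holds. Let $N\le N_0$ be even, and let $\tau\in\cA(S,T,\kappa)$ over $F_1$, where
$v_0\in S$ and $T\smallsetminus S$ contains the places above $ll'$. Then there
is a unitary cuspidal representation $\pi_i\boxtimes\tau$ of
$\GL_{4N}(\A_{F_1})$ with
\[ \rec((\pi_i\boxtimes\tau)_v)=\rec(\pi_{i,F_1,v})\otimes\rec(\tau_v^\sharp) \]
at all finite places. Its infinite components are independent of $\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
{\sl Step 1: The primes.} Choose a large prime $l$, unramified in $F_*$, prime
to the levels, and split in the coefficient fields of the $\pi_i$. Put
$r_i=r_{l,\iota}(\pi_i)$. We may regard $\rbar_i$ as taking values in
$\GL_2(\F_l)$. For $l$ large, $\rbar_i(G_{F_*})\supset\SL_2(\F_l)$ by
\cite[Proposition 0.1]{Dim}. Let $F_2/F$ be the abelian extension cut out by the
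totally even characters $\bar\epsilon\det\rbar_i$. It is totally real. As
$\SL_2(\F_l)$ is perfect, it is still contained in the image of
$G_{F_*F_2(\zeta_l)}$.

Let $E_0$ be the elliptic curve $y^2=x^3-x$. Choose a large prime
$l'\equiv1\bmod4$, different from $l$, unramified in $F_*F_2$ and prime to the
levels. Put $\rbar_0=H^1(E_{0,\overline F},\F_{l'})$. This is absolutely
irreducible on $G_{F_*F_2(\zeta_{l'})}$. Indeed
$\sqrt{-1}\notin F_*F_2(\zeta_{l'})$, and the ratio of the two characters of
$\rbar_0|_{G_{F(\sqrt{-1})}}$ is $\bar\epsilon$ on inertia at some places above
$l'$ and $\bar\epsilon^{-1}$ at others. We take both $l$ and $l'$ greater than
$8N_0\kappa$.

\medskip{\sl Step 2: The fields.} Let $Y_i/F_2$ be the moduli space of elliptic
curves $E$ with symplectic isomorphisms $H^1(E,\F_l)\cong\rbar_i$ and
$H^1(E,\F_{l'})\cong\rbar_0$. It is smooth and geometrically connected. It has
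points at all real places, because $\rbar_i$ and $\rbar_0$ are odd. At each
place above $ll'$ it has points with good ordinary reduction over some finite
extension, and this is an open condition.

Let $F^{\mathrm{av}}$ be generated by $F_*$, $\zeta_{ll'}$ and the fields cut
out by $\rbar_0,\dots,\rbar_k$. By \cite[Lemma 4.1.2]{CHT} there is a totally
real solvable Galois extension $F_3/F$, linearly disjoint from
$F^{\mathrm{av}}$, such that these ordinary points exist over all completions of
$F_0=F_2F_3$ above $ll'$. Apply Moret-Bailly's theorem, in the form
\cite[Proposition 3.1.1]{BLGGT}, to $\Res_{F_0/F}\prod_iY_i$. It gives a totally
real Galois extension $F_4/F$, linearly disjoint from $F^{\mathrm{av}}F_3$ and
split above $ll'$, and points $E_i\in Y_i(F_0F_4)$ with good ordinary reduction
above $ll'$. Put
\[ F'=F_*F_4,\qquad F''=F_0F'. \]
Then $l$ and $l'$ are unramified in $F'$, and $F''/F_1$ is a solvable Galois
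extension. By linear disjointness, $\rbar_i$ is absolutely irreducible on
$G_{F''(\zeta_l)}$ for $i\ge1$, and so is $\rbar_0$ on $G_{F''(\zeta_{l'})}$. Let
$v_0\nmid ll'$ be a place of $F_1$ which splits completely in
$F''F^{\mathrm{av}}$.

\medskip{\sl Step 3: The hypotheses of the lifting theorem.} Let $\tau$ be as in
(2). For $p\in\{l,l'\}$ let $s_p$ be a $p$-adic representation of $G_{F_1}$
attached to $\tau^\sharp$. It is symplectic with multiplier $\epsilon^{1-2N}$.
It is crystalline, its Hodge--Tate weights lie in an interval of length
$2N\kappa+1$, and $p$ is unramified in $F_1$. So it is potentially
diagonalizable, and remains so over $F''$. The same is true of $r_i$, and of
$H^1(E_i,\Q_p)$ for $i\ge0$.

Let $r$ be one of these two-dimensional representations of $G_{F''}$, omitting
$H^1(E_0,\Q_l)$, and let $p$ be its residue characteristic. The weights of $s_p$
are at least $\kappa$ apart, so $r\otimes s_p$ is regular. It is also totally
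odd, polarized and potentially diagonalizable.

We claim that its reduction is irreducible on $G_{F''(\zeta_p)}$. Since
$q_{v_0}\equiv1\bmod p$, the image of $\phi_{v_0}$ has order prime to $p$. So a
decomposition group at $v_0$ acts absolutely irreducibly on $\bar s_p$. This
group lies in $G_{F''(\zeta_p)}$ and acts trivially on $\rbar$. Any invariant
subspace of $\rbar\otimes\bar s_p$ is therefore the tensor product of $\bar s_p$
with an invariant subspace of $\rbar$, and the claim follows.

\medskip{\sl Step 4: The chain of congruences.} By solvable base change,
$s_{l'}|_{G_{F''}}$ is automorphic. Since $E_0$ has complex multiplication,
$H^1(E_0,\Q_{l'})\otimes s_{l'}$ is automorphic over $F''$ by automorphic
induction \cite[Proposition 5.1.3]{BLGG}. The cuspidality needed here holds
because $\tau^\sharp_{v_0}$ is supercuspidal and $v_0$ splits in
$F''(\sqrt{-1})$.

By Theorem \ref{thm:lifting}, $H^1(E_i,\Q_{l'})\otimes s_{l'}$ is automorphic
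over $F''$. It is unramified above $l$, so its companion
$H^1(E_i,\Q_l)\otimes s_l$ is automorphic of level prime to $l$. By Theorem
\ref{thm:lifting} again, $r_i\otimes s_l$ is automorphic over $F''$. It is then
automorphic over $F_1$ by solvable descent \cite[Lemma 2.2.2]{BLGGT}.

Let $\pi_i\boxtimes\tau$ be the unitary normalisation of the resulting RAESDC
representation. The same argument with $s_p$ omitted proves (1), the base change
being non-CM because its residual image contains $\SL_2(\F_l)$. The formula at
finite places is local-global compatibility. At a real place, an RAESDC
representation of even rank is determined by its Hodge--Tate weights, and these
are independent of $\tau$.
\end{proof}

\section{Hilbert modular forms}\label{sec:main}
\subsection{}
Let $\pi_1,\dots,\pi_k$ be non-CM regular algebraic cuspidal automorphic
representations of $\GL_2(\A_F)$, and assume from now on that no two are twists
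of each other by a Hecke character. The unitary normalisation of $\pi_i$ has a
central character $\omega_i$ of finite order, and its Satake parameters
$x_{i,v}$ are conjugacy classes in $U(2)$. At a place of an extension of $F$ with
residue degree $f$ over $v$ we use the classes $x_{i,v}^f$.

Let $V_i$ be the standard representation of the $i$-th factor of $U(2)^k$. For
$a=(a_1,\dots,a_k)\in\Z_{\ge0}^k$ put
\[ R_a=\Sym^{a_1}V_1\otimes\dots\otimes\Sym^{a_k}V_k. \]
We say that a representation $R$ of $U(2)^k$ is \emph{automorphic} (respectively
\emph{cuspidal}) \emph{over $F_1$} if there is an isobaric (respectively
cuspidal) representation of $\GL_{\dim R}(\A_{F_1})$ whose Satake parameter is
$R(x_{1,v},\dots,x_{k,v})$ at almost all places $v$ of $F_1$.

\begin{prop}\label{prop:words}
Let $t\ge1$, and let $F_*/F$ be a finite totally real Galois extension. There is
a finite totally real Galois extension $F'/F$ containing $F_*$ such that, over
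every $F_1$ with $F\subset F_1\subset F'$ and $F'/F_1$ solvable, the $\pi_i$
have base changes as in Proposition \ref{prop:galois}(1) and every tensor
product of at most $t$ of the $V_i$, repetitions allowed, is automorphic.
\end{prop}
\begin{proof}
Put $N_0=2^t$. Choose $\kappa$ as in Proposition \ref{prop:galois}, with
$\kappa\ge\kappa_0(N)$ for all even $N\le N_0$, and take $F'$, $l$, $l'$ from
that proposition. These choices can be made in this order because $\kappa_0(N)$
does not depend on the field.

We argue by induction on the number of factors, starting from the trivial
representation. It suffices to treat one cuspidal constituent at a time. So let
$\Pi$ be a cuspidal representation of $\GL_n(\A_{F_1})$ with $N=2n\le N_0$, whose
Satake parameters are unitary at almost all places. In particular $\Pi$ is
unitary. Let $\pi=\pi_{i,F_1}$. We must find an isobaric representation with the
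Satake parameters of $\pi\otimes\Pi$ at almost all places.

Choose $S$ as in section \ref{subsec:twists}, containing no place above $ll'$.
We require it to contain $v_0$, and every other place prime to $ll'$ at which
$\pi$ or $\Pi$ fails to be unramified and tempered. Let $T$ be its union with the
places above $ll'$. For $v\notin S$ write
\[ L(s,\Pi_v)=\prod_{j=1}^n(1-b_jq_v^{-s})^{-1}, \]
allowing $b_j=0$. We have $|b_j|<q_v^{1/2}$ as $\Pi_v$ is unitary and generic.
Let $\alpha_v$ consist of the products of the $b_j$ with the two Satake
parameters of $\pi_v$. Define $\alpha_v^*$ in the same way from $\Pi^\vee$ and
$\pi^\vee$.

For $\tau\in\cA(S,T,\kappa)$ we have
\[ L^S(s,\alpha\times\tau)=L^S(s,\Pi\times(\pi_i\boxtimes\tau)), \]
and likewise for $\alpha^*$ and the contragredients. The two cuspidal
representations on the right have different ranks. So their complete
$L$-function is entire, bounded in vertical strips \cite{GS}, and satisfies the
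usual functional equation. This gives hypotheses (1) and (2) of Theorem
\ref{thm:converse}, with
\[ \Gamma(s)=\prod_{v\in S}\gamma(s,\Pi_v\times(\pi_i\boxtimes\tau)_v)
   \prod_{v\in T\smallsetminus S}\varepsilon(s,\Pi_v\times(\pi_i\boxtimes\tau)_v). \]
This function is holomorphic on $\Re s<0$, and has polynomial growth on vertical
lines by Stirling's formula. It is also independent of $\tau$. Indeed, for
$v\in S$ the representation $(\pi_i\boxtimes\tau)_v$ does not depend on $\tau$.
For $v\in T\smallsetminus S$ it is unramified, so the $\varepsilon$-factor
depends only on its rank and central character, and $\tau^\sharp$ has trivial
central character. Theorem \ref{thm:converse} now gives what we need.
\end{proof}

\begin{thm}\label{thm:potential}
Let $a_0\ge1$, and let $F_*/F$ be a finite totally real Galois extension. There
is a finite totally real Galois extension $F'/F$ containing $F_*$ such that
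$R_a$ is cuspidal over $F_1$ whenever $\max_ia_i\le a_0$,
$F\subset F_1\subset F'$ and $F'/F_1$ is solvable.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:words} with $t=k2^ka_0$, and fix $F_1$. Suppose that
$\max_i a_i\le2^ka_0$. Then $R_a$ is an integral combination of tensor products
of at most $t$ of the $V_i$, twisted by powers of the $\det V_i$. So there are
distinct cuspidal representations $\Pi$, unitary and tempered almost everywhere,
and integers $m_\Pi$, such that the Satake parameters of $R_a$ are almost
everywhere those of the formal sum $\sum m_\Pi\Pi$.

For two such formal sums put
\[ \langle R,R'\rangle=\lim_{s\to1^+}\frac{\sum_v\tr R_v\,\overline{\tr R'_v}\,q_v^{-s}}
   {-\log(s-1)}, \]
where $R_v$ is the Satake parameter. By Rankin--Selberg theory \cite{JS2},
distinct cuspidal representations are orthonormal. Thus
$\langle R_a,R_a\rangle=\sum m_\Pi^2$. As $\dim R_a>0$, it follows that $R_a$ is
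cuspidal over $F_1$ as soon as $\langle R_a,R_a\rangle=1$.

We also need the fact that $G_{F_1}$ has Zariski dense image in $\PGL_2^k$ under
the product of the projectivisations of the $r_{l,\iota}(\pi_i)$. As $\PGL_2^k$
is connected, it suffices to check this for $G_F$. The closure surjects onto each
factor, since $\pi_i$ is not of CM type. It surjects onto each pair of factors:
otherwise its image would be the graph of an automorphism of $\PGL_2$, which is
inner, and two of the $\pi_i$ would be twists of each other. As $\PGL_2$ is
simple, the closure is the whole product.

We now show by induction on $j$ that $R_a$ is cuspidal over $F_1$ if $a_i=0$ for
$i>j$ and $a_i\le2^{k-j}a_0$ for $i\le j$. The Sato--Tate theorem \cite{BLGG} for
$\pi_{i,F_1}$ gives $\langle\Sym^nV_i,\Sym^nV_i\rangle=1$. So $\Sym^nV_i$ is
cuspidal for every $i$ and every $n\le2^ka_0$, which settles $j=1$. For $j>1$ put
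$\Ad^c_i=\Sym^{2c}V_i\otimes(\det V_i)^{-c}$. The Clebsch--Gordan rule gives
\[ \langle R_a,R_a\rangle=\sum_{0\le c_i\le a_i}
   \bigl\langle\Ad^{c_1}_1\otimes\dots\otimes\Ad^{c_{j-1}}_{j-1},\ \Ad^{c_j}_j\bigr\rangle. \]
Both entries of each pairing are cuspidal, the first by the inductive
hypothesis. So the pairing is $1$ if their Satake parameters agree almost
everywhere, and $0$ otherwise. By the Chebotarev density theorem and the Zariski
density above, they agree only if every $c_i$ is zero. Hence
$\langle R_a,R_a\rangle=1$.
\end{proof}

Let $K/F$ be a finite Galois extension contained in the compositum of a totally
real extension and an abelian extension of $F$. For example, $K$ may be totally
real or CM.

\begin{cor}\label{cor:L}
Let $\rho$ be an irreducible complex representation of $\Gal(K/F)$, and let
$a\in\Z_{\ge0}^k$. For a sufficiently large finite set of places $S$, the Euler
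product
\[ L^S(s,\rho\otimes R_a)=\prod_{v\notin S}
   \det\bigl(1-q_v^{-s}\,\rho(\Frob_v)\otimes R_a(x_{1,v},\dots,x_{k,v})\bigr)^{-1} \]
extends meromorphically to $\C$. Unless $a=0$ and $\rho$ is trivial, it is
holomorphic and non-zero on $\Re s\ge1$.
\end{cor}
\begin{proof}
For $a=0$ this is the classical statement about Artin $L$-functions, so let
$a\ne0$. We may enlarge $K$ to $F_*K_1$, where $F_*/F$ is totally real and Galois
and $K_1/F$ is abelian. The subgroup $\Gal(K/F_*)$ is central and embeds in
$\Gal(K_1/F)$. Hence $\rho=\rho_*\otimes\chi$, where $\chi$ is a character and
$\rho_*$ factors through $\Gal(F_*/F)$.

Take $F'$ from Theorem \ref{thm:potential}. By Brauer's theorem
$\rho_*=\sum_jn_j\Ind_{G_{F_j}}^{G_F}\chi_j$, with $F'/F_j$ solvable and $\chi_j$
a character of $\Gal(F'/F_j)$. Let $\Pi_j$ be the cuspidal representation over
$F_j$ attached to $R_a$. Then
\[ L^S(s,\rho\otimes R_a)=\prod_jL^S(s,\Pi_j\otimes\chi_j\chi)^{n_j}. \]
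Each $\Pi_j$ is unitary of rank greater than one. So each $L$-function on the
right is entire, and is non-zero on $\Re s\ge1$ by \cite{JS1}.
\end{proof}

Enlarge $K$ so that the $\omega_i$ may be regarded as characters of $\Gal(K/F)$,
with $\omega_i(\Frob_v)=\det x_{i,v}$. Put
\[ \cG=\{(\gamma,g_1,\dots,g_k)\in\Gal(K/F)\times U(2)^k:\
   \det g_i=\omega_i(\gamma)\text{ for all }i\}. \]
For almost all $v$, the tuple $(\Frob_v,x_{1,v},\dots,x_{k,v})$ defines a
conjugacy class $x_v$ of $\cG$.

\begin{thm}\label{thm:main}
Let $F$ be a totally real field and $k\ge1$. Let $\pi_1,\dots,\pi_k$ be non-CM,
pairwise twist-inequivalent, regular algebraic cuspidal automorphic
representations of $\GL_2(\A_F)$, and let $K$ and $\cG$ be as above. Then the
classes $x_v$, ordered by the norm of $v$, are equidistributed in the space of
conjugacy classes of $\cG$ for the image of the Haar probability measure.
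\end{thm}
\begin{proof}
The group $\Gal(K/F)\times U(2)^k$ is generated by $\cG$ and the centre of
$U(2)^k$. So the irreducible representations of $\cG$ are the restrictions of the
irreducible representations of this product. On $\cG$ we have
$\det V_i=\omega_i$, so they are the representations $\rho\otimes R_a$. The
theorem follows from Corollary \ref{cor:L} and Serre's criterion
\cite[Appendix to Chapter I]{Ser}.
\end{proof}

The fibre of $\cG$ over $\gamma$ is $\prod_i\zeta_i\SU(2)$, for any $\zeta_i$
with $\zeta_i^2=\omega_i(\gamma)$. This gives a statement about Hecke
eigenvalues.

\begin{cor}\label{cor:explicit}
Keep the hypotheses of Theorem \ref{thm:main}. Let $C$ be a conjugacy class of
$\Gal(K/F)$, and choose $\zeta_i$ with $\zeta_i^2=\omega_i(C)$. As $v$ runs over
the places with $\Frob_v\in C$, the points
\[ \Bigl(\frac{\tr x_{1,v}}{2\zeta_1},\dots,\frac{\tr x_{k,v}}{2\zeta_k}\Bigr) \]
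are equidistributed in $[-1,1]^k$ for the measure
$\prod_{i=1}^k\frac2\pi\sqrt{1-t_i^2}\,dt_i$.
\end{cor}

We end with two examples. By modularity, the corollary applies to any number of
non-CM elliptic curves over $\Q$ which are pairwise non-isogenous over
$\overline\Q$. It also applies to the set of all newforms of weight two on
$\Gamma_0(p)$ for a prime $p$, since these are non-CM and pairwise
twist-inequivalent. So the Sato--Tate conjecture holds for $J_0(p)$, with group
$\SU(2)^g$, where $g$ is the genus of $X_0(p)$.

\end{document}
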